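\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\ind}{ind}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Failure of generic finiteness for steady Navier--Stokes flows at rest at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

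\begin{document}
\maketitle

\begin{abstract}
For a generic force, the stationary Navier--Stokes system has finitely many solutions in a bounded domain, and also in a three-dimensional exterior domain if the velocity at infinity is nonzero. We show that this fails for a fluid at rest at infinity, in $\RR^3$ and in every smooth exterior domain, at every viscosity. We construct a compactly supported flow whose linearized operator is an isomorphism of index $-1$, and we draw three consequences. A nonempty open set of forces with scale-invariant decay has infinitely many Leray solutions. A generic $L^4$ flow with finite Dirichlet integral is a limit of other solutions with the same force. A generic force in the energy class has either continuum many Leray solutions or one that violates the energy equality.
\end{abstract}

\section{Introduction}

The study of large steady flows of a viscous incompressible fluid goes back to Leray \cite{L1933}, who constructed solutions with finite Dirichlet integral in bounded and in exterior domains. General accounts of the subject can be found in \cite{G2011,T1995}.

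These solutions need not be unique \cite{V1966,Y1967}, and it is natural to ask how many there are. Using the Sard--Smale theorem \cite{S1965}, Foias and Temam \cite{FT1977} proved that in a bounded domain their number is finite for an open dense set of forces; see \cite{ST1980} for generic boundary data. Galdi \cite{G2007} extended generic finiteness to three-dimensional exterior domains when the velocity at infinity is \emph{nonzero}. For a fluid at rest at infinity, small data are well understood \cite{F1965,GS1994,BM1995,KY1999,KS2011}. In particular, a small force $\diver F$ with $|F|\leq\epsilon(1+|x|)^{-2}$ has exactly one Leray solution, which decays like $|x|^{-1}$. However, the Fredholm theory of \cite{G2007} relies on the Oseen term, and without it the problem is not well posed in homogeneous Sobolev spaces \cite{G2009}. To our knowledge, it has remained open whether generic finiteness holds in this case. We prove that it does not.

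Two other kinds of non-uniqueness should be distinguished from ours. Hamel's families of solutions \cite[Chapter XII]{G2011} belong to the plane exterior problem. The steady solutions recently constructed in \cite{F2026,CH2026,Z2026} have low regularity, whereas all our solutions have finite Dirichlet integral and satisfy the energy inequality.

Throughout, $\Omega$ is either $\RR^3$ or an exterior domain of $\RR^3$ with smooth boundary, and we consider
\begin{equation}\label{eq:ns}
\begin{cases}
-\nu\Delta u+u\cdot\nabla u+\nabla p=-\diver F,\qquad \diver u=0 & \textnormal{in }\Omega,\\
u=0\ \textnormal{ on }\partial\Omega,\qquad u(x)\to0 & \textnormal{as }|x|\to\infty,
\end{cases}
\end{equation}
with $F\in L^2(\Omega;\RR^{3\times3})$. After rescaling, we may assume that $\nu=1$ and that $\RR^3\setminus\Omega$ lies in the open unit ball.

Our approach is the following. We write \eqref{eq:ns} as $\Phi(u)=g$, where, at a compactly supported flow $a$,
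\[
d\Phi[a]=I+K_a\quad\textnormal{with }K_a\textnormal{ compact}.
\]
If this operator is injective, it is an isomorphism and has an index $\pm1$. We construct a compactly supported flow $U$ in $\RR^3$ of index $-1$ (Theorem~\ref{thm:vortex}). Its dilates
\[
U_\ell(x)=\ell^{-1}U(x/\ell)
\]
have the same linearized operator up to unitary equivalence, while their Dirichlet integrals tend to zero as $\ell\to\infty$. Adding $U_\ell$ to a flow therefore reverses the index at an arbitrarily small cost. Although $\Phi$ is not defined on the whole energy space, we show that each such reversal creates a new Leray solution (Theorem~\ref{thm:flip}).

This has three applications.

The first is the announced negative answer (Theorem~\ref{thm:open}). In the space of tensors with $(1+|x|)^2F$ bounded, which is the space of the small-data theory, there is an open ball all of whose elements have infinitely many Leray solutions. Its center is smooth and arbitrarily small in $L^2$.

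The second concerns generic flows (Theorem~\ref{thm:flows}). In a bounded domain, a generic flow is isolated among the solutions with the same force. Here, a generic flow with $\nabla u\in L^2$ and $u\in L^4$ is an accumulation point of such solutions.

The third concerns the whole energy class (Theorem~\ref{thm:energy}). A generic force has either continuum many Leray solutions, or one for which the energy inequality is strict. Thus finiteness and the energy equality, which hold together generically in bounded domains, do not hold together generically in any open set of forces. We do not know whether the second alternative can be removed. We also do not prove that the additional solutions in Theorem~\ref{thm:open} decay like $|x|^{-1}$.

Several ingredients come from earlier work. The index $-1$ is produced by the centrifugal mechanism that Velte \cite{V1966} and Yudovich \cite{Y1967} used between walls of revolution. An unstable vortex was inserted into a general domain, for the evolution problem, by Albritton, Bru\'e and Colombo \cite{ABC2022,ABC2023}. Our test functions are those of the $T$-coercivity method \cite{BCZ2010}. We use Galerkin degrees as in \cite{BP1969}, and essential sets in the spirit of \cite{F1950}.

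Section~\ref{sec:system} collects the facts on Leray solutions that we need and introduces regular flows. Section~\ref{sec:flip} shows that a change of index creates a solution, and Section~\ref{sec:vortex} constructs $U$. The three applications are proved in Section~\ref{sec:appl}. Two technical proofs are postponed to the appendices.

\paragraph{Notations}
We write $\cD$ for the smooth, compactly supported, divergence-free fields in $\Omega$, and $V$ for its completion for
\[
(u,v)=\int\nabla u:\nabla v\,dx,\qquad \|u\|=(u,u)^{1/2}.
\]
Fields are extended by zero. Then $V$ consists of the divergence-free fields in $L^6(\RR^3)$ with gradient in $L^2$ that vanish outside $\Omega$ \cite[Chapter III]{G2011}. When $\Omega=\RR^3$ we write $V_0$, so that $V\subset V_0$. Our conventions are $(\nabla u)_{ij}=\partial_ju_i$ and $(a\otimes b)_{ij}=a_ib_j$, and $\|\cdot\|_q$ is the $L^q$ norm. We set
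\[
Z=V\cap L^4,\qquad X=\{u\in V:(1+|x|)u\in L^\infty\},\qquad Y=\{F:(1+|x|)^2F\in L^\infty\},
\]
with their natural norms. Note that $X\subset Z$ and $Y\subset L^2$. By the inequalities of Sobolev and Hardy,
\begin{equation}\label{eq:star}
|a|_*:=\sup_{\|w\|\leq1}\big\||a|\,|w|\big\|_2\leq\min\big\{C\|a\|_3,\ 2\big\||x|a\big\|_\infty\big\}.
\end{equation}
The letter $E$ denotes a finite-dimensional subspace of $\cD$, and $\Pi_E$ is the orthogonal projection onto it.

If $K$ is a compact operator on a real Hilbert space and $I+K$ is injective, then $\ind(I+K)=(-1)^m$, where $m$ is the total algebraic multiplicity of the eigenvalues of $K$ in $(-\infty,-1)$. This index is locally constant in $K$, is multiplicative for products and direct sums, and is the sign of the determinant when $K$ has finite rank. If $A$ is compact and $B$ is bounded, then $I+AB$ and $I+BA$ are simultaneously invertible, with the same index.

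\section{The stationary Navier--Stokes system}\label{sec:system}

This section recalls Leray's construction and then introduces the flows around which we linearize.

\subsection{Leray solutions}

The Stokes solution operator $\cS\colon L^2\to V$ is defined by $(\cS F,\varphi)=\int F:\nabla\varphi$ for $\varphi\in V$. It has norm one and is onto, since $\cS\nabla u=u$. We write $\cS_0$ when $\Omega=\RR^3$. We identify the force $-\diver F$ with $g=\cS F$, so that the forces of the energy class are the elements of $V$.

\begin{defi}[Leray solutions]
For $g\in V$, the set $\Sigma(g)$ of Leray solutions consists of the $u\in V$ such that
\begin{equation}\label{eq:weak}
(u,\varphi)-\int u\otimes u:\nabla\varphi=(g,\varphi)\quad\textnormal{for every }\varphi\in\cD,
\end{equation}
and which satisfy the energy inequality $\|u\|^2\leq(g,u)$.
\end{defi}

The mapping
\[
\Phi\colon Z\to V,\qquad\Phi(u)=u-\cS(u\otimes u),
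\]
is smooth. A \emph{Galerkin solution} in $E$ is a zero $u\in E$ of $\Pi_E(\Phi-g)$. It satisfies $\|u\|^2=(g,u)$. If $O\subset V$ is open and $\partial O$ contains no Galerkin solution, we write $d_E(O,g)$ for the Brouwer degree of $\Pi_E(\Phi-g)$ on $O\cap E$, intersected with a large ball if necessary. Since $(\Phi(u),u)=\|u\|^2$ on $E$, we have $d_E(V,g)=1$.

An increasing sequence $(E_n)$ is called \emph{exhausting} if its union is dense in $\cD$ for the norm $\|\nabla\varphi\|_2+\|\nabla\varphi\|_{3/2}$. This norm is separable, so any countable subset of $\cD$ can be included in an exhausting sequence.

\begin{lem}\label{lem:limit}
Let $g_n\to g$ in $V$. Assume that $u_n\in\Sigma(g_n)$ for all $n$, or that $u_n$ is a Galerkin solution for $g_n$ in $E_n$, with $(E_n)$ exhausting. Then $(u_n)$ is bounded and its weak limit points belong to $\Sigma(g)$. In particular, $\Sigma(g)$ is nonempty and weakly compact.
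\end{lem}

\begin{proof}
We have $\|u_n\|\leq\|g_n\|$. By Rellich's theorem we can pass to the limit in \eqref{eq:weak} for each admissible test function. The identity extends to $\cD$ because the nonlinear term is bounded by $\|u\|_6^2\|\nabla\varphi\|_{3/2}$. The energy inequality follows from lower semicontinuity.
\end{proof}

The next lemma is proved in Appendix~\ref{app:density}.

\begin{lem}\label{lem:density}
{\rm(i)} The space $\cD$ is dense in $Z$. There is $C_0$ such that every $h\in X$ is the limit in $Z$ of fields $h_n\in\cD$ with $|h_n|_*\leq C_0\|h\|_X$.

{\rm(ii)} The smooth divergence-free fields with compact support in $\RR^3\setminus\{0\}$ are dense in $V_0$.
\end{lem}

By (i), every $u\in Z$ satisfies $(\Phi(u),u)=\|u\|^2$, and hence $u\in\Sigma(\Phi(u))$. We also need the following known estimate.

\begin{prop}[{\cite{GS1994}; see also \cite[Section V.8]{G2011}}]\label{prop:GS}
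There is $C=C(\Omega)$ such that $\|\cS F\|_X\leq C\|F\|_Y$ for every $F\in Y$.
\end{prop}

For $\Omega=\RR^3$, this follows from the bound $C|x-y|^{-2}$ on the kernel of $\cS_0$.

\subsection{Regular flows}

For a field $a$ with $|a|_*<\infty$ we define operators on $V$ by
\[
K_aw=-\cS(a\otimes w+w\otimes a),\qquad L_a=I+K_a.
\]
Then $\|K_a\|\leq2|a|_*$, and $K_a$ is compact if $a\in\cD$. For $a,w\in Z$,
\begin{equation}\label{eq:taylor}
\Phi(a+w)=\Phi(a)+w-\cS(a\otimes w+w\otimes a)-\cS(w\otimes w).
\end{equation}

\begin{defi}[Regular flows]
A field $a\in\cD$ is regular if $L_a$ is injective. By Fredholm's alternative $L_a$ is then an isomorphism, and we set $M_a=\|L_a^{-1}\|\geq1$ and $\ind(a)=\ind(L_a)$.
\end{defi}

Since $K_{ta}=tK_a$, the flow $ta$ is regular for all $t$ outside a discrete set. Regular flows are therefore dense in $Z$. The following lemma turns invertibility into an energy estimate.

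\begin{lem}\label{lem:mult}
Let $a$ be regular. There are $\rho_a>0$ and a finite-dimensional space $E_a\subset\cD$ containing $a$, with projection $\Pi_a$, that have the following properties. The operator $\hat L_a=I+\Pi_aK_a\Pi_a$ is invertible, has index $\ind(a)$, and satisfies $\|L_a-\hat L_a\|\leq1/(8M_a)$. The operator $T_a=(\hat L_a^{-1})^*$ satisfies $\|T_a\|\leq2M_a$ and $T_a-I=\Pi_a(T_a-I)\Pi_a$. Moreover, for all $v,w\in V$,
\begin{gather}
(\hat L_aw,T_aw)=\|w\|^2,\qquad (L_aw,T_aw)\geq\tfrac34\|w\|^2,\label{eq:coerc}\\
\Big|\int v\otimes v:\nabla(T_a-I)w\Big|\leq\tfrac14\|v\|^2\qquad\textnormal{if }\|\Pi_aw\|\leq\rho_a.\label{eq:cubic}
\end{gather}
\end{lem}

\begin{proof}
Since $K_a$ is compact and $\cD$ is dense, we can choose $E_a$ with $\|K_a-\Pi_aK_a\Pi_a\|\leq1/(8M_a)$. The segment from $L_a$ to $\hat L_a$ then consists of isomorphisms whose inverses have norm at most $2M_a$. This gives all the assertions up to \eqref{eq:coerc}. The integral in \eqref{eq:cubic} is at most $\|v\|_6^2\|\nabla(T_a-I)w\|_{3/2}\leq C_a\|v\|^2\|\Pi_aw\|$, because $E_a$ is finite-dimensional. We take $\rho_a=1/(4C_a)$.
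\end{proof}

\section{Solutions created by a change of index}\label{sec:flip}

We first compute the Galerkin degree near a regular flow. We allow a background $h$ that is small only in the scale-invariant sense.

\begin{lem}\label{lem:degree}
Let $a$ be regular, $M\geq M_a$ and $g\in V$. Let $h\in\cD$ satisfy $|h|_*\leq1/(16M)$, and set $e=8M\|\Phi(a+h)-g\|$. Let $E$ contain $E_a$ and $h$.
\begin{enumerate}
\item[\rm(i)] A Galerkin solution $u\in E$ with $\|\Pi_a(u-a-h)\|\leq\rho_a$ satisfies $\|u-a-h\|\leq e$.
\item[\rm(ii)] If $e<\rho\leq\rho_a$, then $d_E(B(a+h,\rho),g)=\ind(a)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $w\in E$ with $\|\Pi_aw\|\leq\rho_a$. By \eqref{eq:taylor},
\[
\Phi(a+h+w)-g=L_aw+K_hw-\cS(w\otimes w)+\Phi(a+h)-g.
\]
We test with $T_aw\in E$ and use $\int w\otimes w:\nabla w=0$. Lemma~\ref{lem:mult} gives
\[
\big(\Phi(a+h+w)-g,T_aw\big)\geq\big(\tfrac34-\tfrac14-\tfrac14\big)\|w\|^2-\tfrac e4\|w\|=\tfrac14\|w\|\,(\|w\|-e).
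\]
This proves (i). On the sphere $\|w\|=\rho$, both $\Pi_E(\Phi(a+h+w)-g)$ and $\hat L_aw$ have a positive scalar product with $T_aw$. The linear homotopy between them does not vanish there, so the degree is $\operatorname{sign}\det(\hat L_a|_E)=\ind(a)$.
\end{proof}

\begin{thm}[A change of index creates a solution]\label{thm:flip}
Let $a,b$ be regular flows with opposite indices, and let $M\geq\max\{M_a,M_b\}$. Let $g\in V$ and $h\in X$ with $\|h\|_X\leq1/(16C_0M)$. Set
\[
e_a=8M\|\Phi(a+h)-g\|,\qquad e_b=8M\|\Phi(b+h)-g\|,
\]
and assume that
\begin{equation}\label{eq:flip}
e_a<\rho_a,\qquad e_b<\rho_b,\qquad\|a-b\|+e_b<\rho_a.
\end{equation}
Then there exists $v\in\Sigma(g)$ such that $\|v-a-h\|\leq e_a$ and $\|v-b-h\|\geq\rho_b$.
\end{thm}

\begin{proof}
Choose $\rho$ with $e_b<\rho<\min\{\rho_b,\rho_a-\|a-b\|\}$. Take $h_n$ as in Lemma~\ref{lem:density} and an exhausting sequence with $E_n$ containing $E_a$, $E_b$ and $h_n$. The residuals computed with $h_n$ converge to $e_a$ and $e_b$.

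For large $n$, Lemma~\ref{lem:degree}(ii) shows that the nested balls $B(b+h_n,\rho)\subset B(a+h_n,\rho_a)$ have different degrees. Hence there is a Galerkin solution $u_n\in E_n$ in the larger ball and outside the smaller one. Applying Lemma~\ref{lem:degree}(i) to $a$ and then to $b$, we get
\[
\|u_n-a-h_n\|\leq e_a+o(1),\qquad\|\Pi_b(u_n-b-h_n)\|>\rho_b.
\]
Since $\Pi_b$ has finite rank, both bounds pass to a weak limit $v$, as non-strict inequalities. By Lemma~\ref{lem:limit}, $v\in\Sigma(g)$.
\end{proof}

\section{A regular flow of index $-1$}\label{sec:vortex}

We construct the flow in the whole space and then insert it into $\Omega$.

\subsection{Construction in the whole space}

We use cylindrical coordinates $(r,\theta,z)$. The axisymmetric fields of $V_0$ form an orthogonal sum $V_m\oplus V_\theta$ of meridional fields $w_re_r+w_ze_z$ and swirls $w_\theta e_\theta$. For such fields, the expression of $|\nabla w|^2$ in these coordinates gives
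\begin{equation}\label{eq:hardy}
\|w_r/r\|_2^2+\|w_\theta/r\|_2^2\leq\|w\|^2.
\end{equation}
For a function $\Gamma(r,z)$, define $C_\Gamma\colon V_\theta\to V_m$ and $D_\Gamma\colon V_m\to V_\theta$ by
\[
(C_\Gamma w,\varphi)=\int\frac{2\Gamma}{r^2}\,w_\theta\varphi_r\,dx,\qquad
(D_\Gamma w,\varphi)=\int(w\cdot\nabla\Gamma)\frac{\varphi_\theta}r\,dx.
\]
By \eqref{eq:hardy} and Hardy's inequality,
\begin{equation}\label{eq:CD}
\|C_\Gamma\|\leq2\|\Gamma\|_\infty,\qquad\|D_\Gamma\|\leq\|r\partial_r\Gamma\|_\infty+2\big\||x|\partial_z\Gamma\big\|_\infty.
\end{equation}
Both operators are compact when $\Gamma\in C_c^\infty(\{r>0\})$. The bounded operator $C_1$, obtained for $\Gamma\equiv1$, describes the linearization around a potential vortex. The following lemma is proved by an explicit computation in Appendix~\ref{app:kernel}.

\begin{lem}\label{lem:kernel}
There is $\gamma\in C_c^\infty(\{r>0\})$ such that $I+C_1D_\gamma$ is an isomorphism of $V_m$ of index $-1$.
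\end{lem}

\begin{thm}\label{thm:vortex}
There is a smooth divergence-free field $U$, with compact support in $\RR^3\setminus\{0\}$, such that $L_U$ is an isomorphism of $V_0$ of index $-1$.
\end{thm}

\begin{proof}
Let $a=\Gamma e_\theta/r$ with $\Gamma\in C_c^\infty(\{r>0\})$. For axisymmetric $w$,
\[
a\cdot\nabla w+w\cdot\nabla a=\frac{w_r\partial_r\Gamma+w_z\partial_z\Gamma}{r}\,e_\theta-\frac{2\Gamma}{r^2}w_\theta\,e_r.
\]
Hence, on $V_m\oplus V_\theta$,
\[
L_a=\begin{pmatrix}I&-C_\Gamma\\ D_\Gamma&I\end{pmatrix}
=\begin{pmatrix}I&-C_\Gamma\\0&I\end{pmatrix}
\begin{pmatrix}I+C_\Gamma D_\Gamma&0\\0&I\end{pmatrix}
\begin{pmatrix}I&0\\ D_\Gamma&I\end{pmatrix},
\]
and the triangular factors have index $1$.

Fix $\beta\in C_c^\infty(\RR;[0,1])$ with $\beta(0)=1$, and set
\[
\beta_n=\beta(n^{-3}\log r)\,\beta(n^{-3}\log|x|),\qquad\Gamma_n=n\beta_n+\gamma/n\in C_c^\infty(\{r>0\}).
\]
By \eqref{eq:CD}, $\|D_{\beta_n}\|\leq Cn^{-3}$. By \eqref{eq:hardy} and dominated convergence, $C_{\beta_n}\to C_1$ strongly. Since $D_\gamma$ is compact,
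\[
C_{\Gamma_n}D_{\Gamma_n}=(C_{\beta_n}+n^{-2}C_\gamma)(n^2D_{\beta_n}+D_\gamma)\longrightarrow C_1D_\gamma\quad\textnormal{in norm}.
\]
Thus, for large $n$ and $a=\Gamma_ne_\theta/r$, the restriction of $L_a$ to $V_m\oplus V_\theta$ is an isomorphism of index $-1$. This remains true for $U=ta$ with $t$ close to $1$, and we choose such a $t$ for which $L_U$ is invertible on $V_0$.

The operator $K_U$ commutes with rotations about the axis, so it preserves $(V_m\oplus V_\theta)^\perp$. On this space, the generalized eigenspace of a nonzero real eigenvalue is a finite-dimensional real representation of $SO(2)$ without nonzero fixed vectors. Its dimension is therefore even. This space contributes the factor $+1$ to the index.
\end{proof}

\subsection{Insertion at a large scale}

Let $U_\ell(x)=\ell^{-1}U(x/\ell)$. The unitary map $w\mapsto\ell^{-1/2}w(\cdot/\ell)$ of $V_0$ conjugates $K_U$ to $K_{U_\ell}$, and
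\begin{equation}\label{eq:scale}
\|U_\ell\|=\ell^{-1/2}\|U\|,\qquad\|U_\ell\|_4=\ell^{-1/4}\|U\|_4.
\end{equation}
After a dilation, we may assume that $U$ is supported in an annulus $A=\{1<|x|<R\}$. We write $M_U$ for the norm of $L_U^{-1}$ on $V_0$.

\begin{prop}\label{prop:insert}
Let $a\in\cD$ be regular and $M>\max\{M_a,M_U\}$. For all large $\ell$, the flow $b=a+U_\ell$ is regular, $\ind(b)=-\ind(a)$, and $M_b<M$.
\end{prop}

\begin{proof}
Let $\epsilon>0$. Choose $E\subset\cD$ with $\|K_a-\Pi_EK_a\Pi_E\|\leq\epsilon$. By Lemma~\ref{lem:density}(ii), there is also a finite-dimensional space $E'$ of test fields supported in $\RR^3\setminus\{0\}$ with $\|K_U-\Pi_{E'}K_U\Pi_{E'}\|\leq\epsilon$ on $V_0$. For large $\ell$, the dilated space $E'_\ell$ lies in $\cD$ and is orthogonal to $E$, since the supports are disjoint.

The operator $K_{U_\ell}$ on $V$ is the compression of the same operator on $V_0$. Hence $L_b=I+K_a+K_{U_\ell}$ is within $2\epsilon$ of
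\[
I+\Pi_EK_a\Pi_E+\Pi_{E'_\ell}K_{U_\ell}\Pi_{E'_\ell}.
\]
This operator is block diagonal. For small $\epsilon$ it has index $-\ind(a)$, and its inverse has norm at most $\max\{M_a,M_U\}+O(\epsilon)$, uniformly in $\ell$. The conclusion follows by taking $\epsilon$ small.
\end{proof}

\section{Applications}\label{sec:appl}

We now combine Theorems~\ref{thm:flip} and~\ref{thm:vortex} to produce solutions.

\subsection{An open set of forces with infinitely many solutions}

We place a copy of $U$ at each of infinitely many scales. Let $\Lambda\geq4R$, and consider sequences such that
\begin{equation}\label{eq:lac}
\ell_1\geq\Lambda,\qquad\ell_{k+1}\geq\Lambda\ell_k.
\end{equation}
Set
\[
u_*=\sum_{k\geq1}U_{\ell_k},\qquad F_*=\nabla u_*-u_*\otimes u_*.
\]
The terms of the sum are supported in the disjoint annuli $A_k=\ell_kA$. Therefore $u_*\in X$, the tensor $F_*\in Y$ is smooth, $|\diver F_*|\leq C(1+|x|)^{-3}$, and $\Phi(u_*)=\cS F_*$. We first show that $u_*$ persists under perturbations of the force in $Y$.

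\begin{lem}\label{lem:ift}
There are $\Lambda$, $\delta_0>0$ and $C_2$, depending only on $U$ and $\Omega$, with the following property. If \eqref{eq:lac} holds and $\|F-F_*\|_Y<\delta_0$, there is $h\in X$ such that $\Phi(u_*+h)=\cS F$ and $\|h\|_X\leq C_2\|F-F_*\|_Y$.
\end{lem}

\begin{proof}
Let $Qh=u_*\otimes h+h\otimes u_*$. By \eqref{eq:taylor}, we can take $h=\cS G$, provided that $G\in Y$ solves
\[
G-Q\cS G=F-F_*+\cS G\otimes\cS G.
\]
By Proposition~\ref{prop:GS} and the contraction principle, it suffices to invert $I-Q\cS$ on $Y$ with a uniform bound. The operator $Q\cS$ is uniformly bounded, and its range lies in the space $Y_1$ of tensors of $Y$ that vanish outside $\bigcup_kA_k$. It is thus enough to invert $I-Q\cS$ on $Y_1$.

We identify $Y_1$ with $\ell^\infty(L^\infty(A))$ through $G_k(y)=\ell_k^2G(\ell_ky)$, $y\in A$. The two norms are equivalent, uniformly in the sequence. Let $G\in Y_1$ with $\|G\|_Y\leq1$.

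We first remove the obstacle. The field $v=\cS_0G$ satisfies $\|v\|_{C^2(B_2)}\leq C/\ell_1$, by the bounds on the kernel and its derivatives. Let $\eta\in C_c^\infty(B_2)$ equal $1$ on $B_1$, and set
\begin{equation}\label{eq:potential}
Pv(x)=\int_0^1s\,v(sx)\times x\,ds,\qquad\tilde v=\curl(\eta Pv).
\end{equation}
Then $\tilde v=v$ on $B_1$, so $v-\tilde v\in V$ and $\cS G=v-\tilde v+\cS\nabla\tilde v$. Proposition~\ref{prop:GS} gives
\[
|\cS G-\cS_0G|\leq C\ell_1^{-1}(1+|x|)^{-1}\quad\textnormal{in }\Omega.
\]

Next we separate the scales. On $A_k$, the field $\cS_0(G1_{A_j})$ is bounded by $C\ell_j\ell_k^{-2}$ if $j<k$, and by $C\ell_j^{-1}$ if $j>k$. Summing over $j$, we obtain
\[
\ell_k\,\big|\cS G-\cS_0(G1_{A_k})\big|\leq C/\Lambda\quad\textnormal{on }A_k.
\]
Consequently $I-Q\cS$ is within $C/\Lambda$ of the diagonal operator all of whose entries equal $I-Q_U\cS_0$ on $L^\infty(A)$, where $Q_Uw=U\otimes w+w\otimes U$.

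The operator $Q_U\cS_0$ is compact, since $\cS_0$ maps $L^\infty(A)$ boundedly into H\"older continuous fields. If $G=Q_U\cS_0G$, then $w=\cS_0G\in V_0$ satisfies $L_Uw=0$, so $w=0$ and $G=0$. Thus $I-Q_U\cS_0$ is invertible, and it remains to take $\Lambda$ large.
\end{proof}

\begin{thm}[Failure of generic finiteness]\label{thm:open}
There is $\delta>0$ with the following property. For every $\epsilon>0$ there is a smooth tensor $F_*\in Y$ with $\|F_*\|_2<\epsilon$ such that, whenever $\|F-F_*\|_Y<\delta$, problem \eqref{eq:ns} has infinitely many Leray solutions. More precisely, $\Sigma(\cS F)$ contains a solution $u\in X$ and a sequence of solutions $v_k\neq u$ that converges to $u$ in $V$.
\end{thm}

\begin{proof}
Let $M=M_U+1$, and choose $\delta\leq\delta_0$ with $C_2\delta\leq\min\{1,1/(16C_0M)\}$. For a sequence satisfying \eqref{eq:lac}, write
\[
a_k=\sum_{j\leq k}U_{\ell_j},\qquad a_0=0,\qquad\tau_k=\|u_*-a_k\|\leq2\|U\|\,\ell_{k+1}^{-1/2}.
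\]
By orthogonality, $\tau_k$ decreases and $\|a_j-a_k\|\leq\tau_k$ for $j\geq k$. The functions $|x||a_k|$ and $|x||u_*|$ are bounded by a constant that depends only on $U$. Hence \eqref{eq:star} gives $C_3=C_3(U)$ such that
\begin{equation}\label{eq:residual}
\|\Phi(a_k+h)-\Phi(u_*+h)\|\leq C_3\tau_k\qquad\textnormal{if }\|h\|_X\leq1.
\end{equation}

We now choose the scales inductively. The flow $a_0$ is regular, with $M_{a_0}=1$. Suppose that $a_k$ is regular with $M_{a_k}<M$. By Proposition~\ref{prop:insert}, we can take $\ell_{k+1}$ so large that \eqref{eq:lac} holds, $a_{k+1}$ is regular, $M_{a_{k+1}}<M$ and $\ind(a_{k+1})=-\ind(a_k)$. We also require that $(8MC_3+1)\,2\|U\|\ell_{k+1}^{-1/2}<\rho_{a_k}$, so that
\begin{equation}\label{eq:choice}
(8MC_3+1)\,\tau_k<\rho_{a_k}\qquad\textnormal{for every }k\geq0.
\end{equation}
By \eqref{eq:scale}, $\|F_*\|_2<\epsilon$ if $\ell_1$ is large.

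Let $\|F-F_*\|_Y<\delta$, let $h$ be given by Lemma~\ref{lem:ift}, and set $u=u_*+h\in\Sigma(\cS F)$. By \eqref{eq:residual} and \eqref{eq:choice}, condition \eqref{eq:flip} holds for $(a,b)=(a_k,a_{k+1})$ and $g=\cS F$. Theorem~\ref{thm:flip} yields $v_k\in\Sigma(\cS F)$ such that
\[
\|v_k-u\|\leq(8MC_3+1)\tau_k\to0,\qquad\|v_k-a_{k+1}-h\|\geq\rho_{a_{k+1}}>\tau_{k+1}=\|u-a_{k+1}-h\|.
\]
The second inequality shows that $v_k\neq u$.
\end{proof}

\begin{rem}
Take instead $h=0$ and $g=\Phi(a_n)$. The same argument gives solutions $v_0,\dots,v_{n-1}$. They are distinct, because $\|v_j-a_{k+1}\|<\rho_{a_{k+1}}\leq\|v_k-a_{k+1}\|$ for $j>k$. Hence smooth compactly supported forces of arbitrarily small norm in $V$ can have arbitrarily many Leray solutions.
\end{rem}

\subsection{Generic flows are not isolated}

The previous construction is not exceptional: its conclusion holds for most flows in $Z$.

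\begin{thm}\label{thm:flows}
There is a residual subset of $Z$ such that each of its elements $u$ is the limit in $V$ of a sequence in $\Sigma(\Phi(u))\setminus\{u\}$.
\end{thm}

\begin{proof}
Let $Z_n$ be the set of $u\in Z$ for which some $v\in\Sigma(\Phi(u))$ satisfies $0<\|v-u\|<1/n$. It suffices to show that the interior of $Z_n$ is dense.

Let $a$ be regular, $M=\max\{M_a,M_U\}+1$ and $b=a+U_\ell$. By \eqref{eq:scale}, $b\to a$ in $Z$ as $\ell\to\infty$. Fix $\ell$ so large that Proposition~\ref{prop:insert} applies and
\[
8M\|\Phi(a)-\Phi(b)\|+\|a-b\|<\min\{\rho_a,1/n\}.
\]
For every $u$ close enough to $b$ in $Z$, condition \eqref{eq:flip} holds with $h=0$ and $g=\Phi(u)$. We also have $\|u-b\|<\rho_b$ and $e_a+\|a-u\|<1/n$. The solution $v$ given by Theorem~\ref{thm:flip} then satisfies $0<\|v-u\|<1/n$. Thus $b$ is interior to $Z_n$, and we conclude by the density of regular flows.
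\end{proof}

\subsection{Generic forces in the energy class}

For a general force, no solution is known to lie in $Z$, so we cannot linearize. We work instead with sets of solutions of nonzero degree.

We call $g\in V$ \emph{conservative} if every $u\in\Sigma(g)$ satisfies $\|u\|^2=(g,u)$. A \emph{cylinder} is a set $O=\{u\in V:\Pi_Eu\in D\}$, where $D$ is open in $E$. Cylinders are weakly open, their closures and boundaries are weakly closed, and finite intersections of cylinders are cylinders.

Suppose that $\Sigma(g)\cap\partial O=\emptyset$. By Lemma~\ref{lem:limit}, there are $\delta>0$ and $E_0$ such that, for $\|g'-g\|<\delta$ and $E\supset E_0$, the set $\partial O$ contains no Leray solution and no Galerkin solution in $E$ for $g'$. In particular,
\begin{equation}\label{eq:stable}
d_E(O,g')=d_E(O,g).
\end{equation}
We say that $O$ is \emph{essential} for $g$ if $\Sigma(g)\cap\partial O=\emptyset$ and every $E$ is contained in some $\tilde E$ with $d_{\tilde E}(O,g)\neq0$. This property is open in $g$, and it implies $\Sigma(g)\cap O\neq\emptyset$. The cylinder $V$ is essential for every force.

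\begin{lem}[Splitting]\label{lem:split}
Let $g$ be conservative, and let finitely many cylinders be essential for $g$. There are forces $g'$ arbitrarily close to $g$ such that each of these cylinders contains two cylinders with disjoint closures that are essential for $g'$.
\end{lem}

\begin{proof}
We treat one cylinder $O$, since the same choices work for finitely many. By \eqref{eq:scale}, we may replace $U$ by a dilate for which $\|U\|+\|U\|_4^2$ is as small as we wish, and in particular smaller than the $\delta$ in \eqref{eq:stable}. Let $\Pi,\hat L,T,\rho$ be given by Lemma~\ref{lem:mult} for $U$ in $V_0$. Take points $x_j$ with $|x_j|\to\infty$, and denote by $U_j,\Pi_j,\hat L_j,T_j$ the translates by $x_j$. For large $j$, the range of $\Pi_j$ lies in $\cD$, and $O$ is invariant under translation by elements of this range. Set $g_j=g+\Phi(U_j)$, so that $\|g_j-g\|<\delta$.

For $t\in[0,1]$, let $J_t=I-(1-t)\Pi_j$ and $L^t_j=tL_{U_j}+(1-t)\hat L_j$. We call $w\in V$ a \emph{$t$-solution} if
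\begin{equation}\label{eq:tsol}
\begin{gathered}
(L_j^tw,\varphi)-\int J_tw\otimes J_tw:\nabla J_t\varphi=(J_tg,\varphi)\quad\textnormal{for every }\varphi\in\cD,\\
(L^t_jw,w)\leq(J_tg,w).
\end{gathered}
\end{equation}
If $u\in\Sigma(g_j)$, then $u-U_j$ is a $1$-solution. The inequality is obtained by subtracting \eqref{eq:weak}, tested with $U_j$, from the energy inequality.

\emph{Step 1. For large $j$, every $t$-solution $w\in\overline O$ with $\|\Pi_jw\|\leq\rho$ satisfies $w\in O$ and $\|\Pi_jw\|<\rho/2$.}

Let $w_j$ be such $t_j$-solutions along a subsequence, with $t_j\to t$. Since $\|L_j^{t_j}-\hat L_j\|\leq1/8$, the inequality in \eqref{eq:tsol} gives
\begin{equation}\label{eq:bound}
\tfrac78\|w_j\|^2\leq\|g\|\,\|w_j\|+\|K_U\|\rho^2.
\end{equation}
After a further extraction, $w_j\rightharpoonup u$ in $V$ and $w_j(\cdot+x_j)\rightharpoonup W$ in $V_0$. The translates $W(\cdot-x_j)$ converge weakly to zero, so $\liminf\|w_j\|^2\geq\|u\|^2+\|W\|^2$.

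Testing with a fixed $\varphi\in\cD$, we see that $u$ satisfies \eqref{eq:weak}. Either $u$ violates the energy inequality or $u\in\Sigma(g)$. As $g$ is conservative, $\|u\|^2\geq(g,u)$ in both cases.

Let $L^t=tL_U+(1-t)\hat L$ on $V_0$. Since $L^t-I$ is compact and $\Pi_jg\to0$, the inequality in \eqref{eq:tsol} yields
\begin{equation}\label{eq:profile}
\|u\|^2-(g,u)+(L^tW,W)\leq0.
\end{equation}
Hence $(L^tW,W)\leq0$. We now test \eqref{eq:tsol} with $(T_j-I)w_j$ and pass to the limit. By \eqref{eq:cubic}, this gives $(L^tW,(T-I)W)\leq\frac14\|W\|^2$. Adding the last two inequalities and using \eqref{eq:coerc}, we find $\frac34\|W\|^2\leq\frac14\|W\|^2$.

Thus $W=0$ and $\Pi_jw_j\to0$. Moreover, \eqref{eq:profile} now shows that $u\in\Sigma(g)\cap\overline O\subset O$. Hence $w_j\in O$ for large $j$, which proves the claim.

\emph{Step 2. Computation of the degrees.}

Fix a large $j$, and let $E$ contain the range of $\Pi_j$. Consider on $E$ the homotopy
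\[
\Psi_t(w)=\Pi_E\big[L_j^tw-J_t\cS(J_tw\otimes J_tw)-J_tg\big].
\]
Its zeros satisfy the second line of \eqref{eq:tsol} with equality. Those with $\|\Pi_jw\|\leq\rho$ are bounded by \eqref{eq:bound}, and their weak limits along exhausting sequences are $t$-solutions. Therefore the conclusion of Step~1 also holds for the zeros of $\Psi_t$, once $E$ is large enough.

We have $\Psi_1(w)=\Pi_E(\Phi(U_j+w)-g_j)$. The map $\Psi_0$ is the product of $\hat L_j$ on the range of $\Pi_j$, which has negative determinant, and of $\Pi_{E'}(\Phi-g)$ on $E'=(I-\Pi_j)E$. Define
\[
O^-=O\cap\{\|\Pi_j(u-U_j)\|<\rho/2\},\qquad O^+=O\cap\{\|\Pi_j(u-U_j)\|>\rho\}.
\]
Homotopy invariance gives $d_E(O^-,g_j)=-d_{E'}(O,g)$.

We can repeat the argument with $L_j^t$ replaced by $I$ and with no constraint on $\Pi_jw$. In that case $\|w\|\leq\|g\|$, and \eqref{eq:profile} gives $u\in\Sigma(g)$ at once. For $j$ and then $E$ large, we obtain $d_E(O,g)=d_{E'}(O,g)$. By \eqref{eq:stable} and additivity, it follows that
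\[
d_E(O^-,g_j)=-d_E(O,g),\qquad d_E(O^+,g_j)=2\,d_E(O,g)
\]
for all large $E$. By Step~1 and the choice of $\delta$, no element of $\Sigma(g_j)$ lies on $\partial O^\pm$. Both cylinders are thus essential for $g'=g_j$, and their closures are disjoint.
\end{proof}

\begin{thm}\label{thm:energy}
For every $g$ in a residual subset of $V$, either $\Sigma(g)$ has the cardinality of the continuum, or some $u\in\Sigma(g)$ satisfies $\|u\|^2<(g,u)$.
\end{thm}

\begin{proof}
Let $\mathcal C$ be the closure of the set of conservative forces. The second alternative holds outside $\mathcal C$, and $\partial\mathcal C$ is nowhere dense. It thus suffices to prove that the first alternative holds on a residual subset of the interior $\mathcal U$ of $\mathcal C$.

We construct families $\cW_k$ of pairwise disjoint open sets, each family having a dense union in $\mathcal U$. Each member of $\cW_k$ carries $2^k$ cylinders with disjoint closures, which are essential for all its elements. Each member of $\cW_{k+1}$ lies in a member of $\cW_k$, and two of its cylinders lie in each cylinder of that member.

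Start with $\cW_0=\{\mathcal U\}$ and the cylinder $V$. Every nonempty open subset of a member of $\cW_k$ contains a conservative force. By Lemma~\ref{lem:split}, it contains a nonempty open set on which all $2^k$ cylinders split. We take for $\cW_{k+1}$ a maximal disjoint family of such open sets.

The set $\bigcap_k\bigcup\cW_k$ is residual in $\mathcal U$. Each of its elements $g$ determines a binary tree of cylinders. Along any branch $(O_k)$, the sets $\Sigma(g)\cap\overline{O_k}$ are nonempty, nested and weakly compact, so they have a common point. Different branches give different solutions. Since $V$ is separable, $\Sigma(g)$ has exactly the cardinality of the continuum.
\end{proof}

\begin{rem}
Smooth compactly supported tensors give a dense set of forces in $V$. If the Leray solutions for these forces satisfy the energy equality, which to our knowledge is open, then $\mathcal C=V$ and a generic force has continuum many Leray solutions.
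\end{rem}

\appendix

\section{Proof of Lemma~\ref{lem:density}}\label{app:density}

Let $\eta\in C_c^\infty(B_2;[0,1])$ equal $1$ on $B_1$, and set $\eta_s=\eta(\cdot/s)$.

(i) Let $h\in Z$, $s>1$ and $N_s=\{s<|x|<2s\}$. The function $h\cdot\nabla\eta_s$ has zero mean on $N_s$. Bogovskii's operator \cite[Section III.3]{G2011} and scaling give $b_s\in H_0^1(N_s)$ such that
\[
\diver b_s=h\cdot\nabla\eta_s,\qquad\|\nabla b_s\|_2\leq Cs^{-1}\|h\|_{L^2(N_s)}.
\]
By the inequalities of Sobolev and H\"older, $\|b_s\|_q\leq C\|h\|_{L^q(N_s)}$ for $q=3,4$. Together with Hardy's inequality, this shows that $h^s=\eta_sh-b_s\to h$ in $Z$ as $s\to\infty$. If $h\in X$, then $\|h\|_{L^3(N_s)}\leq C\|h\|_X$, so \eqref{eq:star} gives $|h^s|_*\leq C\|h\|_X$.

Finally, $h^s$ is a divergence-free field in $H_0^1(\Omega\cap B_{2s})$. It is therefore a limit of elements of $\cD$ in $H^1$, hence in $L^3$ and in $L^4$. We conclude by \eqref{eq:star} and a diagonal argument.

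(ii) Let $\varphi$ be a divergence-free test field in $\RR^3$, and let $P$ be as in \eqref{eq:potential}. The field $\varphi-\curl(\eta_sP\varphi)$ vanishes near the origin. Since $P\varphi(0)=0$, we have $\|\curl(\eta_sP\varphi)\|=O(s^{1/2})$ as $s\to0$. \qed

\section{Proof of Lemma~\ref{lem:kernel}}\label{app:kernel}

We concentrate $\gamma$ near a circle, which reduces the problem to the sign of a $2\times2$ determinant. Here $\xi=(r,z)$, $x=(r_x,z_x)$ and $y=(r_y,z_y)$ denote points of the half-plane $\{r>0\}$, equipped with the measure $dr\,dz$. We set $y_0=(1,0)$.

\emph{Step 1. The kernel.} The operator $(-\Delta)^{-1}$ maps a swirl $fe_\theta$ to the swirl with component $\int\cG(\xi,y)f(y)\,r_y\,dy$, where
\[
\cG(\xi,y)=\frac{q(\sigma)}{\sqrt{rr_y}},\qquad
\sigma=\frac{r^2+r_y^2+(z-z_y)^2}{2rr_y},\qquad
q(\sigma)=\frac1{4\pi}\int_0^{2\pi}\frac{\cos\theta\,d\theta}{\sqrt{2(\sigma-\cos\theta)}}.
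\]
As $\sigma\to1$, we have $q=O(|\log(\sigma-1)|)$ and $q'=O((\sigma-1)^{-1})$. As $\sigma\to\infty$, we have $q=O(\sigma^{-3/2})$ and $q'=O(\sigma^{-5/2})$. For $y$ near $y_0$, it follows that $\cG=O(|\log|\xi-y||)$ and $\nabla_y\cG=O(|\xi-y|^{-1})$ near the pole, while away from it
\begin{equation}\label{eq:far}
|\cG|+|\nabla_y\cG|\leq Cr(1+|\xi|)^{-3}.
\end{equation}

Let $\mu\geq0$ be smooth, of integral one, and supported in a small disc centered at $y_0$. Define $\cA\colon V_m\to L^2(\mu\,dy;\RR^2)$ by $\cA w=(rw_z,-rw_r)$. This is the gradient of the stream function of $w$, and $\cA$ is compact. For $p\in L^2(\mu\,dy;\RR^2)$, let $p^\perp=(-p_2,p_1)$, and define $\cB p\in V_\theta$ by
\[
(\cB p,\varphi)=-2\pi\int\mu\,p^\perp\cdot\nabla(\varphi_\theta/r_y)\,dy.
\]
An integration by parts shows that $D_\mu=\cB\cA$. Moreover, $\cB p=ve_\theta$ with
\[
v(\xi)=-\int\mu\,p^\perp\cdot\nabla_y\big(\cG(\xi,y)/r_y\big)\,dy.
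\]

The field $C_1\cB p$ solves the Stokes system with force $f=2vr^{-2}e_r$, which belongs to $L^1\cap L^{6/5}(\RR^3)$ by \eqref{eq:far}. It is therefore the curl of the vector potential
\[
\frac1{8\pi}\int_{\RR^3}\frac{f(\mathbf x')\times(\mathbf x-\mathbf x')}{|\mathbf x-\mathbf x'|}\,d\mathbf x'
=\Big(\int(z-z_x)\,\cG(\xi,x)\,v(\xi)\,\frac{d\xi}r\Big)e_\theta.
\]
Its stream function is thus $-\int\mu\,p^\perp\cdot\nabla_y\cH(x,y)\,dy$, where
\[
\cH(x,y)=\frac{r_x}{r_y}\int(z-z_x)\,\cG(\xi,x)\,\cG(\xi,y)\,\frac{d\xi}r.
\]
Consequently, $\cA C_1\cB$ is the integral operator on $L^2(\mu\,dy;\RR^2)$ with kernel
\[
\mathbb M(x,y)=\begin{pmatrix}-\partial_{r_x}\partial_{z_y}\cH&\partial_{r_x}\partial_{r_y}\cH\\-\partial_{z_x}\partial_{z_y}\cH&\partial_{z_x}\partial_{r_y}\cH\end{pmatrix}.
\]
This kernel is continuous near $(y_0,y_0)$. Indeed, $\nabla_x[(z-z_x)\cG(\xi,x)]$ has only a logarithmic singularity and depends continuously on $x$ in $L^3_{\rm loc}$, while $\nabla_y\cG(\xi,y)$ depends continuously on $y$ in $L^{3/2}_{\rm loc}$. Away from the poles, \eqref{eq:far} provides an integrable majorant.

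\emph{Step 2. The matrix $\mathbb M_0=\mathbb M(y_0,y_0)$ has negative determinant.} The function $\cH$ depends on the heights only through $z_x-z_y$, and it is odd in this variable. Hence $\mathbb M_0=\operatorname{diag}(\partial_1H(1,1),\partial_2H(1,1))$, where
\[
H(r_1,r_2)=-\partial_{z_y}\cH\big((r_1,0),(r_2,0)\big)
=r_1^{1/2}r_2^{-5/2}\int\frac{z^2}{r^3}\,q(\sigma_1)\,q'(\sigma_2)\,d\xi,
\qquad\sigma_i=\frac{|\xi|^2+r_i^2}{2rr_i}.
\]
We use hyperbolic polar coordinates $(\sigma,\alpha)\in(1,\infty)\times(0,2\pi)$ centered at $y_0$, defined by
\[
\sigma=\frac{|\xi|^2+1}{2r},\qquad
\kappa:=\frac{|\xi|^2-1}{2r}=\sqrt{\sigma^2-1}\,\cos\alpha,\qquad
\zeta:=\frac zr=\sqrt{\sigma^2-1}\,\sin\alpha.
\]
Then $r=(\sigma-\kappa)^{-1}$ and $r^{-2}d\xi=d\sigma\,d\alpha$, so that $z^2r^{-3}d\xi=\zeta^2r\,d\sigma\,d\alpha$. Also, $\partial_{r_1}\sigma_1=-\kappa$ at $r_1=1$. The angular integrals are elementary:
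\[
\int_0^{2\pi}\zeta^2r\,d\alpha=2\pi(\sigma-1),\qquad
\int_0^{2\pi}\zeta^2r\kappa\,d\alpha=\pi(\sigma-1)^2.
\]
The second follows from the first and from $r\kappa=r\sigma-1$.

Let $I_0=\int_1^\infty q^2\,d\sigma$ and $I_1=\int_1^\infty(\sigma-1)^2q'^2\,d\sigma$. Both are finite and positive. We obtain
\[
H(1,1)=2\pi\int_1^\infty(\sigma-1)\,qq'\,d\sigma=-\pi I_0,\qquad
\partial_1H(1,1)=\tfrac12H(1,1)-\pi I_1=-\tfrac\pi2I_0-\pi I_1<0.
\]
Since $H$ is homogeneous of degree $-1$, Euler's identity gives
\[
\partial_2H(1,1)=-H(1,1)-\partial_1H(1,1)=\tfrac{3\pi}2I_0+\pi I_1>0.
\]

\emph{Step 3. Conclusion.} Fix $t$ so large that $\det(I+t\mathbb M_0)<0$. The operator $p\mapsto p+t\mathbb M_0\int p\mu\,dy$ acts as $I+t\mathbb M_0$ on constants and as the identity on their orthogonal complement. It has index $-1$, and the norm of its inverse does not depend on $\mu$. By the continuity of $\mathbb M$, its distance in norm to $I+t\cA C_1\cB$ tends to zero as the support of $\mu$ shrinks to $y_0$. For a small enough support, $I+t\cA C_1\cB$ is thus an isomorphism of index $-1$. The same then holds for $I+tC_1\cB\cA=I+C_1D_{t\mu}$, and we take $\gamma=t\mu$. \qed

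\begin{thebibliography}{99}

\bibitem{ABC2022} D. Albritton, E. Bru\'e and M. Colombo. Non-uniqueness of Leray solutions of the forced Navier--Stokes equations. \emph{Ann. of Math.} 196 (2022), 415--455.

\bibitem{ABC2023} D. Albritton, E. Bru\'e and M. Colombo. Gluing non-unique Navier--Stokes solutions. \emph{Ann. PDE} 9 (2023); arXiv:2209.03530.

\bibitem{BCZ2010} A.-S. Bonnet-Ben Dhia, P. Ciarlet Jr. and C. M. Zw\"olf. Time harmonic wave diffraction problems in materials with sign-shifting coefficients. \emph{J. Comput. Appl. Math.} 234 (2010), 1912--1919.

\bibitem{BM1995} W. Borchers and T. Miyakawa. On stability of exterior stationary Navier--Stokes flows. \emph{Acta Math.} 174 (1995), 311--382.

\bibitem{BP1969} F. E. Browder and W. V. Petryshyn. Approximation methods and the generalized topological degree for nonlinear mappings in Banach spaces. \emph{J. Funct. Anal.} 3 (1969), 217--245.

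\bibitem{CH2026} A. Cheskidov and H. Hou. On non-uniqueness of mild solutions and stationary singular solutions to the Navier--Stokes equations. arXiv:2603.03666 (2026).

\bibitem{F1965} R. Finn. On the exterior stationary problem for the Navier--Stokes equations, and associated perturbation problems. \emph{Arch. Rational Mech. Anal.} 19 (1965), 363--406.

\bibitem{FT1977} C. Foias and R. Temam. Structure of the set of stationary solutions of the Navier--Stokes equations. \emph{Comm. Pure Appl. Math.} 30 (1977), 149--164.

\bibitem{F1950} M. K. Fort Jr. Essential and non essential fixed points. \emph{Amer. J. Math.} 72 (1950), 315--322.

\bibitem{F2026} M. Fujii. Sharp non-uniqueness for the Navier--Stokes equations in scaling critical spaces. arXiv:2602.19846 (2026).

\bibitem{G2007} G. P. Galdi. Further properties of steady-state solutions to the Navier--Stokes problem past a three-dimensional obstacle. \emph{J. Math. Phys.} 48 (2007), 065207.

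\bibitem{G2009} G. P. Galdi. A steady-state exterior Navier--Stokes problem that is not well-posed. \emph{Proc. Amer. Math. Soc.} 137 (2009), 679--684.

\bibitem{G2011} G. P. Galdi. \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations. Steady-State Problems.} 2nd ed., Springer, 2011.

\bibitem{GS1994} G. P. Galdi and C. G. Simader. New estimates for the steady-state Stokes problem in exterior domains with applications to the Navier--Stokes problem. \emph{Differential Integral Equations} 7 (1994), 847--861.

\bibitem{KS2011} A. Korolev and V. \v{S}ver\'ak. On the large-distance asymptotics of steady state solutions of the Navier--Stokes equations in 3D exterior domains. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 28 (2011), 303--313.

\bibitem{KY1999} H. Kozono and M. Yamazaki. Uniqueness criterion of weak solutions to the stationary Navier--Stokes equations in exterior domains. \emph{Nonlinear Anal.} 38 (1999), 959--970.

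\bibitem{L1933} J. Leray. \'Etude de diverses \'equations int\'egrales non lin\'eaires et de quelques probl\`emes que pose l'hydrodynamique. \emph{J. Math. Pures Appl.} 12 (1933), 1--82.

\bibitem{ST1980} J.-C. Saut and R. Temam. Generic properties of Navier--Stokes equations: genericity with respect to the boundary values. \emph{Indiana Univ. Math. J.} 29 (1980), 427--446.

\bibitem{S1965} S. Smale. An infinite dimensional version of Sard's theorem. \emph{Amer. J. Math.} 87 (1965), 861--866.

\bibitem{T1995} R. Temam. \emph{Navier--Stokes Equations and Nonlinear Functional Analysis.} 2nd ed., SIAM, 1995.

\bibitem{V1966} W. Velte. Stabilit\"at und Verzweigung station\"arer L\"osungen der Navier--Stokesschen Gleichungen beim Taylorproblem. \emph{Arch. Rational Mech. Anal.} 22 (1966), 1--14.

\bibitem{Y1967} V. I. Yudovich. An example of loss of stability and generation of a secondary flow in a closed vessel. \emph{Mat. Sb.} 74(116) (1967), 565--579.

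\bibitem{Z2026} X. Zhao. Compactly supported finite-energy stationary solutions of the three-dimensional Navier--Stokes equations. arXiv:2608.17383 (2026).

\end{thebibliography}

\end{document}
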